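\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\bf\arabic{paraga}.}\ }

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\Pb{\mathbb P}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cR{\mathcal R}
\def\cW{\mathcal W}
\def\eps{\varepsilon}

\begin{document}

\title{\textbf{Polynomial instability of most solutions for finitely differentiable quasi-convex Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $C^k$-small perturbation of a quasi-convex integrable Hamiltonian with $n$ degrees of freedom, every solution is stable for a polynomially long time, and if $k>2n$ most solutions are stable forever. The known unstable solutions fill sets of very small measure. We prove that for $n\geq 3$ and $k<(3n-2)/2$ instability can be the rule: there are smooth perturbations, of $C^k$ norm less than $\eps$, for which all solutions outside a set of measure $\eps$ leave a given ball of actions in a time polynomial in $1/\eps$. This includes $C^3$-small perturbations with three degrees of freedom. The perturbation is chosen at random, and the proof rests on the separation of two orbits in a random flow.
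\end{abstract}

\section{Introduction}\label{s1}

This paper deals with the long-time behaviour of the actions in a Hamiltonian system
\[
\begin{cases}
H(\theta,I)=h(I)+f(\theta,I), \quad (\theta,I)\in\T^n\times\R^n,\\
|f|_{C^k}<\eps\ll 1.
\end{cases}
\]
We ask what a solution picked at random can do when only a finite number $k$ of derivatives of $f$ are known to be small.

\paraga When $k>2n$ and $h$ is non-degenerate, KAM theory gives the answer: invariant tori fill the phase space up to a set of small measure, so most actions stay almost constant for all time (\cite{Bou20}, \cite{Kou20}, improving on \cite{Pos82}). For $k<2n$ a torus of prescribed frequency can be destroyed (\cite{Her83}, \cite{CW13}), and for $k<n+1$ Herman showed that all invariant Lagrangian graphs can be destroyed at once (see \cite{Wan14}). These converse results do not say that a typical solution moves. Its actions could still be confined by secondary tori, or by other invariant sets.

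\paraga Nekhoroshev's theory \cite{Nek77} applies to every solution, over a finite time. For a quasi-convex $h$ and $k\geq 3$, Bounemoura \cite{Bou10} proved that
\[ |I(t)-I(0)|\leq c_1\eps^{\frac1{2n}},\quad |t|\leq c_2\eps^{-\frac{k-2}{2n}}. \]
Barbieri, Marco and Massetti \cite{BMM22} raised the time exponent to $\frac12+\frac{k-1}{2n}$, up to a logarithmic factor, for $k\geq n+1$. A polynomial bound is the best one can hope for, because of examples with a polynomial speed of drift (see \cite{KL08} and the discussion in \cite{Bou10}).

\paraga Such examples, like that of Arnold \cite{Arn64} and the generic results that followed it (see \cite{KZ20}), produce exceptional solutions. Unstable sets of positive measure were built in \cite{MS04} and \cite{LMS19}, but their measure is extremely small. Chirikov's criterion \cite{Chi79} predicts much more: once resonances overlap, most solutions should wander. As for the standard map, the difficulty is to follow a set of large measure for a long time in a system which is not uniformly hyperbolic.

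We will show (Theorem~\ref{main}) that this large-scale instability does occur, in polynomial time, as soon as
\[ n\geq 3,\qquad k<\frac{3n-2}{2}. \]
In this range, therefore, polynomial stability cannot be improved to anything longer by discarding a set of initial conditions, unless one discards nearly all of them. For $n\geq5$ the range goes beyond Herman's bound $n+1$.

\paraga Our system consists of a chaotic part, the \emph{pump}, weakly coupled to a rotor whose action drifts. This is the picture of the ``stochastic pump'' proposed heuristically in \cite{TLL80}, and couplings localized in one factor go back to Herman's construction in \cite{MS02}. The pump is a standard-like map with a random potential of high frequency. As in \cite{KP80}, an orbit meets independent values of the potential as long as it does not return close to itself. We first add a very small noise, an idea used for the standard map in \cite{BXY17}, and show that the pump amplifies it. For this we study the motion of two points, as is done for stochastic flows in \cite{BS88}, \cite{DKK04} and \cite{BBP21}.

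The independence just mentioned is lost long before the rotor has moved, and two further arguments are needed. The first turns our short-time estimate into a lower bound on transport (Proposition~\ref{transport}). The second allows us to replace the noise by a Hamiltonian perturbation (Proposition~\ref{noreturn}).

\section{Main result}\label{s2}

\paraga We write $\T^n=\R^n/\Z^n$ and $\cD_R=\T^n\times B_R$, with $B_R=(-R,R)^n$. For a real $k>0$, $|\,.\,|_{C^k(\cD_R)}$ is the usual $C^k$ norm, or the H\"older norm if $k$ is not an integer. The integrable Hamiltonian is
\begin{equation}\label{ham}\tag{$\ast$}
h(I)=\tfrac12\left(I_1^2+\cdots+I_{n-1}^2\right)+I_n .
\end{equation}
It is analytic and quasi-convex on every $B_R$, so the estimates of \cite{Bou10} apply to its perturbations.

\paraga Here is our result.

\begin{theorem}\label{main}
Let $n\geq3$, $0<k<(3n-2)/2$ and $R>0$, and let $h$ be as in~(\ref{ham}). There exist $a=a(n,k)>0$ and $\eps_0=\eps_0(n,k,R)>0$ with the following property. For every $0<\eps\leq\eps_0$ there is $f\in C^\infty(\T^n\times\R^n)$, with $|f|_{C^k(\cD_R)}<\eps$, such that the solutions of $H=h+f$ satisfy
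\[
\mathrm{Leb}\,\big\{(\theta(0),I(0))\in\cD_R \;\big|\; I(t)\in B_R \text{ for all } 0\leq t\leq\eps^{-a}\big\}<\eps .
\]
\end{theorem}

In particular, outside a set of measure $\eps$, every solution with $I(0)\in B_{R/2}$ drifts by at least $R/2$ before the time $\eps^{-a}$. Every invariant subset of $\cD_R$, such as the union of all invariant tori of any kind contained in it, has measure less than $\eps$.

The theorem also holds for the Hamiltonian $e^h$, whose Hessian is positive definite. Indeed $e^H-e^h=e^h(e^f-1)$ has $C^k$ norm of order $\eps$ on $\cD_R$, and $e^H$ has the same orbits as $H$, run at a speed which differs by a bounded factor.

Let us also say what we do not prove. The exponent $a$ is very large and we have not tried to optimize it. The proof uses the product structure of~(\ref{ham}). Finally, we make no claim in the range $(3n-2)/2\leq k\leq 2n$.

\paraga The construction depends on a large integer $K$, which will be of the order of a power of $1/\eps$. We write $u\lesssim v$ if $u\leq Cv$ with $C$ depending only on $n,k,R$, and $u\ll v$ if $u/v\to0$ as $K\to\infty$. A quantity is \emph{negligible} if it is at most $\exp(-K^c)$ for some $c>0$ and all large $K$. This property survives multiplication by any fixed power of $K$. Tori carry their Haar probability measure, $|E|$ is the measure of a set $E$, and $|\,.\,|_2$ is the $L^2$ norm. On a torus, $\|\,.\,\|$ is the distance to the origin for the supremum norm.

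\paraga In Section~\ref{s3} we construct the pump and prove that it amplifies noise. In Section~\ref{s4} we couple it to the rotor, prove the drift, and remove the noise.

\section{Probabilistic part}\label{s3}

\paraga We may assume $k\geq3$. Put $m=n-2\geq1$, so that $(3n-2)/2=2+3m/2$, and
\[ \delta=\frac{2+3m/2-k}{16m}\in\left(0,\tfrac1{10}\right). \]
We will use three times and two lengths:
\[
L=\lceil K^{m(1-9\delta)}\rceil,\quad \tau=\lceil LK^{\delta}\rceil,\quad T=\lceil LK^{3\delta}\rceil,\quad
\rho=K^{-1+5\delta},\quad \lambda=(LK^{2\delta})^{-1/m}.
\]
They satisfy $1\ll L\ll\tau\ll T\leq K^m$, $K^{-1}\ll\rho\ll\lambda\ll1$, and
\begin{equation}\label{scales}
\tau\lambda^m+T\rho^m+(T\lambda^m)^{-1}\lesssim K^{-\delta}.
\end{equation}

Fix a non-zero smooth function $\psi$ with compact support in $(-\frac12,\frac12)^m$. Let $\Xi$ be the convolution of $\psi$ with a white noise on $\R^m/K\Z^m$, and define the random potential
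\[ V(x)=K^{-2}L^{-3/2}\,\Xi(Kx),\qquad x\in\T^m. \]
The pump is the symplectic map
\[ F_V(x,y)=\big(x+y,\;y-\nabla V(x+y)\big) \]
of $\cW=\T^m\times\T^m$, whose points are denoted by $w=(x,y)$.

The exponent in the theorem can be read from these definitions. Independent Hessians of size $L^{-3/2}$ separate nearby orbits in a time $L$; this is the band-edge scaling of \cite{DG84}. A typical orbit needs a time close to $K^m$ to return within $1/K$ of itself. So we can take $L$ almost equal to $K^m$, and then $V$ has size about $K^{-2-3m/2}$.

\paraga Let $\sigma=K^{-\alpha}$, where the exponent $\alpha\geq3m$ will be fixed in Section~\ref{s4}. The size required of $K$ may depend on $\alpha$. Let $(\zeta_t)_{t\in\Z}$ be independent and uniform in $[-\sigma,\sigma]^{2m}$. The \emph{pump chain} is
\[ w_{t+1}=F_V(w_t)+\zeta_t,\qquad w_t=(x_t,y_t), \]
which defines $w_t$ for all $t\in\Z$ once $w_0$ is given. If $w_0$ is uniform and independent of the $\zeta_t$, the chain is stationary. For a given $V$, we denote by $P_t(w,w')$ its transition density in $t\geq1$ steps. Since $F_V$ preserves the measure, $P_t\leq\sigma^{-2m}$ and $|P_t(w,\cdot)|_2$ is non-increasing in $t$.

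The aim of this section is to bound $|P_\tau(w,\cdot)|_2$, for most $w$, by a power of $K$ which does not depend on $\alpha$. We do so in~\ref{choice}, after some elementary estimates in~\ref{elem} and a study in~\ref{indep} of the case where the potential is drawn anew at each step.

\subsection{Elementary estimates}\label{elem}

The field $V$ is smooth, stationary, centered and Gaussian, and its restrictions to sets at mutual distance at least $1/K$ are independent.

\begin{lemma}\label{field}
(i) With probability tending to $1$, $|V|_{C^k}\leq K^{-\delta}$.

(ii) The covariance matrix of $\nabla V(p)-\nabla V(0)$ is at least $cL^{-3}\min(\|p\|,1/K)^2\,\mathrm{Id}$, with $c>0$ independent of $K$ and $p$.

(iii) The law of $\nabla^2\Xi(0)$ does not depend on $K$ and is non-degenerate on the space of symmetric matrices. Moreover $\E|\nabla^2\Xi(p)-\nabla^2\Xi(0)|^2\lesssim\min(1,|p|^2)$.
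\end{lemma}

\begin{proof}
The $C^{2n}$ norm of $\Xi$ on a unit cube has Gaussian tails, so with probability tending to $1$ it is at most $\log K$ on all the $K^m$ unit cubes. Then, interpolating if $k$ is not an integer,
\[ |V|_{C^k}\lesssim K^{k-2}L^{-3/2}\log K\leq K^{-5m\delta/2}\log K, \]
which gives (i).

No non-zero differential operator with constant coefficients annihilates $\psi$. This gives the non-degeneracy in (iii), and the rest of (iii) is clear. For unit vectors $e,e'$ and small $s>0$, the variance of $\partial_e\Xi(se')-\partial_e\Xi(0)$ is $\int|\partial_e\psi(\cdot+se')-\partial_e\psi|^2$, which is equivalent to $s^2\int|\partial_{e'}\partial_e\psi|^2$ as $s\to0$. The variance is positive for every non-zero translation, and constant when the supports are disjoint. By compactness and rescaling we get (ii).
\end{proof}

We say that the chain is \emph{straight} on an interval of time containing $0$ if, on this interval,
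\[ \|x_t-x_0-ty_0\|\leq\rho,\qquad \|y_t-y_0\|\leq\rho/T . \]
The \emph{independent chain} is $\bar w_{t+1}=F_{V_t}(\bar w_t)+\zeta_t$, where the $V_t$ are independent copies of $V$. In the next lemma, probabilities refer both to the potentials and to the noise.

\begin{lemma}\label{tube}
Let $t_*\leq T$ and $w_0=\bar w_0=(x,y)$, with $\|ty\|\geq3\rho$ for $1\leq t\leq t_*$. One can define $V$ and the $V_t$ on the same probability space, independently of the noise, in such a way that outside an event of negligible probability $w_t=\bar w_t$ for $0\leq t\leq t_*$. Moreover, the probability that the pump chain is not straight on $[-t_*,t_*]$ is negligible. Both bounds are uniform in $(x,y)$.
\end{lemma}

\begin{proof}
In the independent chain, $\nabla V_t$ is evaluated at a point independent of $V_t$. The successive kicks are therefore independent centered Gaussian vectors, of variance $\lesssim K^{-2}L^{-3}$. We have
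\[ \frac{\rho/T}{K^{-1}L^{-3/2}T^{1/2}}\gtrsim K^{\delta/2}, \]
so, up to a negligible probability, all the partial sums of the first $T$ kicks are at most $\rho/(4T)$. As $T^2\sigma\ll\rho$, the independent chain is then straight on $[0,t_*]$, and $\nabla V_t$ is evaluated in the open cube $Q_t$ of center $x+(t+1)y$ and radius $\rho$.

The cubes $Q_0,\dots,Q_{t_*-1}$ are at mutual distance at least $\rho>1/K$. Hence the families $(V|_{Q_t})$ and $(V_t|_{Q_t})$ have the same law, and we may take them equal. The two chains then coincide on the event above. For negative times the same argument applies to $w_{t-1}=F_V^{-1}(w_t-\zeta_{t-1})$, since $F_V^{-1}(x,y)=(x-y-\nabla V(x),y+\nabla V(x))$.
\end{proof}

\subsection{The independent case}\label{indep}

Consider two points moved by the same maps $F_{V_t}$ and the same translations. If $(\Delta x,\Delta y)$ is their difference, use the coordinates $(\Delta x,\Delta x+\Delta y)$. By stationarity of the $V_t$, the difference evolves in law as the Markov chain $(p_{t-1},p_t)$ given by
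\begin{equation}\label{sep}
p_{t+1}-2p_t+p_{t-1}=\nabla V_t(0)-\nabla V_t(p_t),\qquad t\geq0 .
\end{equation}

We will use Furstenberg's theorem in the following form (\cite{Fur63}; \cite{BL85}, Part~A, Chapter~III). \emph{Let $M_1,M_2,\dots$ be independent matrices of determinant one, with the same law and $\E\log|M_1|<\infty$. Assume that the closed group generated by the support of this law is not compact and preserves no finite union of non-zero proper subspaces. Then $j^{-1}\E\log|M_j\cdots M_1e|$ converges to a positive constant, uniformly in the unit vector $e$.}

\begin{lemma}\label{lyap}
There exist an integer $j$ and $s\in(0,1)$, independent of $K$, such that the following holds for large $K$. Consider~(\ref{sep}) in $\R^m$, and put $q_t=L(p_t-p_{t-1})$ and $u_t=(p_t,q_t)$. If $0<|u_0|\leq K^{-2}$, then
\[ \E\,|u_{jL}|^{-s}\leq(1-s/2)\,|u_0|^{-s}. \]
\end{lemma}

\begin{proof}
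Let $\Xi_t$ be the field defining $V_t$, and set
\[ S_t=\int_0^1\nabla^2\Xi_t(\gamma Kp_t)\,d\gamma,\qquad W_t=L^{-1/2}\sum_{0\leq i<t}S_i,\qquad \tilde q_t=q_t+W_tp_t . \]
Equation~(\ref{sep}) reads $q_{t+1}=q_t-(W_{t+1}-W_t)p_t$ and $p_{t+1}=p_t+q_{t+1}/L$, that is
\begin{equation}\label{euler}
\begin{pmatrix}p_{t+1}\\ \tilde q_{t+1}\end{pmatrix}
=\Big(\mathrm{Id}+\frac1L\,\mathcal N(W_{t+1})\Big)\begin{pmatrix}p_t\\ \tilde q_t\end{pmatrix},
\qquad
\mathcal N(W)=\begin{pmatrix}-W&\mathrm{Id}\\-W^2&W\end{pmatrix}.
\end{equation}
Since $\mathcal N(W)^2=0$, the inverse step is obtained by changing the sign of $\mathcal N$. So, for any fixed $j$ and with $W_*=\max_{t\leq jL}|W_t|$,
\begin{equation}\label{apriori}
\big|\log(|u_t|/|u_0|)\big|\leq C_j(1+W_*^2),\qquad t\leq jL .
\end{equation}
The process $W_t$ is a martingale whose increments are conditionally Gaussian, of variance $\lesssim1/L$. Hence $W_*$ has Gaussian tails, and $X=\log(|u_{jL}|/|u_0|)$ satisfies $\E e^{c_j|X|}\leq C'_j$ for some $c_j>0$, uniformly in $K$ and $u_0$.

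Now let $K\to\infty$, with $|u_0|\leq K^{-2}$ and $u_0/|u_0|\to e$. By~(\ref{apriori}), $K\max_{t\leq jL}|p_t|\to0$ in probability. Lemma~\ref{field}(iii) and Doob's inequality then give
\[ \max_{t\leq jL}\Big|W_t-L^{-1/2}\sum_{0\leq i<t}\nabla^2\Xi_i(0)\Big|\longrightarrow0 \]
in probability. Thus $W_t$, as a function of $t/L$, converges in law for the uniform topology to a non-degenerate Brownian motion on symmetric matrices.

For a continuous path $W$ on $[0,1]$ with $W(0)=0$, solve the linear differential equation for $(p,\tilde q)$ with matrix $\mathcal N(W)$, and let $M(W)$ be its time-one map, written in the variables $p$ and $q=\tilde q-Wp$. It depends continuously on $W$, and for smooth $W$ it is the time-one map of $\dot p=q$, $\dot q=-\dot Wp$. As~(\ref{euler}) is the Euler scheme of this linear equation, $u_{jL}/|u_0|$ converges in law to $M_j\cdots M_1e$, where the $M_i$ are independent and distributed as $M(W)$ for a Brownian path $W$.

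The support of this law contains $M(W)$ for every smooth $W$ with $W(0)=0$. Taking $W=0$, and then paths which move very quickly from $0$ to $-S$ and stay there, we see that the closed group it generates contains
\[ \begin{pmatrix}\mathrm{Id}&\mathrm{Id}\\0&\mathrm{Id}\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}\mathrm{Id}&0\\S&\mathrm{Id}\end{pmatrix}
\quad\text{for every symmetric }S. \]
These matrices generate $\mathrm{Sp}(2m,\R)$. By Furstenberg's theorem we can fix $j$ such that $\E\log|M_j\cdots M_1e|\geq2$ for all unit $e$. By uniform integrability and compactness of the sphere, $\E X\geq1$ for all large $K$ and all $0<|u_0|\leq K^{-2}$. Finally, for $s$ small enough,
\[ \E e^{-sX}\leq1-s+\tfrac12s^2\,\E\big(X^2e^{s|X|}\big)\leq1-s/2. \qedhere \]
\end{proof}

\begin{proposition}\label{twopoint}
There is $C_0$, depending only on $n$, with the following property. Consider~(\ref{sep}) in $\T^m$, and assume that $(p_{-1},p_0)$ is independent of the $V_t$ and has a density at most $\sigma^{-2m}$. Then the law of $(p_{\tau-2},p_{\tau-1})$ is the sum of a measure with density at most $K^{C_0}$ and of a measure of negligible mass.
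\end{proposition}

\begin{proof}
Each step of the chain is an average of measure-preserving bijections, so it does not increase the supremum of a density. Put $r_0=K^{-m-3}$ and $r_1=K^{-3m-4}$. Call a time $t\geq0$ \emph{collapsed} if $\|p_{t-1}\|$ and $\|p_t\|$ are both less than $\exp(-K^{\delta/4})$, and \emph{separated} if $\|p_t\|$ and $\|p_{t+1}\|$ are both at least $r_1$. By the bound on the initial density, the probability of a collapsed time before $\tau$ is negligible.

Let $t_1=\lceil LK^{\delta/2}\rceil$. We claim that from any state, with probability at least $1/2$, a collapsed or separated time occurs in $[0,t_1]$.

We first look for a time at which $\|p_t\|\geq r_0$. We may assume that $\|p_0\|,\|p_1\|<r_0$ and that the time $1$ is not collapsed. Lift $p_0,p_1$ to small vectors of $\R^m$, so that $|u_1|\geq\frac12\exp(-K^{\delta/4})$. As long as the lifted $p_t$ stay in $(-r_0,r_0)^m$, we have $|u_t|\leq K^{-2}$. By Lemma~\ref{lyap}, the probability that this lasts for $ijL$ more steps is at most $(1-s/2)^i|u_1|^{-s}$. So, with probability tending to $1$, the lift leaves this cube before the time $t_1$. Also with probability tending to $1$, all the matrices $S_t$, $t\leq t_1$, have norm at most $K$. In that case the first point outside the cube has norm less than $1/2$, and hence satisfies $\|p_t\|\geq r_0$.

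At the first time when $\|p_t\|\geq r_0$, Lemma~\ref{field}(ii) shows that $p_{t+1}$ is conditionally the projection of a Gaussian vector with covariance at least $cL^{-3}r_0^2\,\mathrm{Id}$. Since $r_1\ll L^{-3/2}r_0$, this time is separated with probability tending to $1$. This proves the claim.

Applying the claim on about $K^{\delta/2}$ successive intervals, we find that up to a negligible probability there is a separated time $t\leq\tau-3$. Fix $t$. By Lemma~\ref{field}(ii), used at the steps $t$ and $t+1$, the law of $(p_{t+1},p_{t+2})$ restricted to the event that $t$ is separated has a density $\lesssim(L^{3/2}/r_1)^{2m}$. This bound persists at later times. Summing over $t\leq\tau\leq K^m$ gives the result.
\end{proof}

\subsection{Choice of the potential}\label{choice}

Let
\[ \cG=\{(x,y)\in\cW \;|\; \|ty\|\geq3\rho \text{ for } 1\leq t\leq\tau\}, \]
so that $|\cW\setminus\cG|\lesssim K^{-\delta}$. Let $\Sigma\subset\cG$ be the union of the cubes of the grid of mesh $K^{-m-2}$ which are contained in
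\[ \{(x,y)\in\cW \;|\; \|x\|\leq\lambda,\ \|ty\|\geq3\lambda \text{ for } 1\leq t\leq2\tau\}. \]
The coupling with the rotor will take place in $\Sigma$. Since $\rho\ll\lambda$, we have the implication
\begin{equation}\label{once}
w_0\in\Sigma \text{ and the chain is straight on } [-\tau,\tau]
\ \Longrightarrow\ w_t\in\cG\setminus\Sigma \text{ for } 0<|t|\leq\tau .
\end{equation}

\begin{proposition}[The pump]\label{pump}
There is an integer $C_1\geq1$, depending only on $n$ and not on $\alpha$, such that for large $K$ one can choose $V$ with the following properties, where $B=K^{C_1}$.
\begin{itemize}
\item[(a)] $|V|_{C^k}\leq K^{-\delta}$.
\item[(b)] $\int_\cG|P_\tau(w,\cdot)|_2^2\,dw\leq B$ and $\int_\Sigma|P_\tau(\cdot,w)|_2^2\,dw\leq B$.
\item[(c)] For the stationary pump chain, the probability that $w_0\in\Sigma$ and that the chain is not straight on $[-\tau,\tau]$ is negligible.
\item[(d)] For the stationary pump chain, the first time $t\geq0$ such that $w_t\in\Sigma$ exists and lies in $[\tau,T]$, except with probability $\lesssim K^{-\delta}$.
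\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{field}(i) and Markov's inequality, it suffices to prove (b), (c) and (d) on average over $V$. For (c) this is Lemma~\ref{tube}.

For (b), fix $w\in\cG$. Let $w_t,w'_t$ be two chains starting at $w$, with the same potential and the same $\zeta_1,\dots,\zeta_{\tau-2}$, but with independent first noises. Let $\varpi\leq\sigma^{-2m}$ be the density of the difference of two independent noises. Conditioning on $\zeta_1,\dots,\zeta_{\tau-2}$ and using Jensen's inequality, we get, for each $V$,
\[ |P_\tau(w,\cdot)|_2^2\leq\E\,\varpi\big(F_V(w_{\tau-1})-F_V(w'_{\tau-1})\big). \]
Now average over $V$. By Lemma~\ref{tube} we may replace both chains by the independent ones, with a negligible error. The difference $w_1-w'_1$ has density $\varpi$ and undergoes $\tau-1$ steps of~(\ref{sep}). As $\int\varpi=1$, Proposition~\ref{twopoint} bounds the average by $K^{C_0}+1$. This gives the first inequality.

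For the second one, split the integral of $P_\tau(w',w)^2$ over $\cW\times\Sigma$ according to whether $w'\in\cG$ or not. The first part has just been bounded. The second is at most $\sigma^{-2m}\,\Pb(w_0\in\Sigma,\ w_{-\tau}\notin\cG)$, which is negligible by (c) and~(\ref{once}).

For (d), a visit to $\Sigma$ before the time $\tau$ has probability at most $\tau|\Sigma|\lesssim\tau\lambda^m$. Next, consider the three conditions on $w_0=(x,y)$:
\[ \min_{1\leq t\leq T}\|ty\|\geq3\rho,\qquad \min_{1\leq t\leq2\tau}\|ty\|\geq4\lambda,\qquad \min_{1\leq t\leq T}\|x+ty\|\leq\lambda/2 . \]
The first two fail on sets of measure $\lesssim T\rho^m$ and $\lesssim\tau\lambda^m$. The points $x+ty$ are uniform and pairwise independent, so by Chebyshev's inequality the third fails on a set of measure at most $(T\lambda^m)^{-1}$. If the first holds, the chain is straight on $[0,T]$ up to a negligible probability. The other two then imply that it visits $\Sigma$ by the time $T$, because $\rho\ll\lambda$ and $\tau K^{-m-2}\ll\lambda$. We conclude with~(\ref{scales}).
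\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s4}

\paraga Starting from $B=K^{C_1}$, we define successively
\begin{gather*}
\eta=(K^{2m+2}B)^{-1},\qquad D=B\eta^{-2},\qquad \mu=D^{-4n-1},\qquad M=K^2\mu^{-1},\\
N=(KM\eta^{-2})^2,\qquad r=(KBN^3)^{-1},\qquad \sigma=r^{4n+1}.
\end{gather*}
These are integer powers of $K$, with exponents depending only on $n$. The coupling will have size $\mu$ and will vary on cubes of side $1/D$. The time of drift will be $N$, and the noise will be imitated on cubes of side $r$. The last equality fixes $\alpha$. This is legitimate precisely because $C_1$ does not depend on $\alpha$. From now on $V$ is the potential given by Proposition~\ref{pump}.

Let $\Lambda=\lceil12R\rceil$. The rotor is the map $A(\varphi,J)=(\varphi+J,J)$ of $\cR=\T\times(\R/\Lambda\Z)$, whose points are denoted by $v=(\varphi,J)$. We also set
\[ \kappa(\varphi,J)=(\varphi,J+\mu\sin2\pi\varphi),\qquad \chi(\varphi,J)=e^{2\pi iJ/\Lambda}. \]

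\paraga We first choose the places where the rotor is kicked, in such a way that they cannot be guessed from the past and the future of the pump. For $E\subset\Sigma$, let $\nu_E$ be the law of $(w_{-\tau},w_\tau)$ for the stationary pump chain, restricted to the event $w_0\in E$. It has mass $|E|$ and density $\int_EP_\tau(w',w)P_\tau(w,w'')\,dw$.

\begin{lemma}\label{sample}
There are a smooth function $\vartheta$ supported in $\Sigma$, with $|\vartheta|_{C^{2n}}\lesssim D^{4n}$, and open sets $E_0,E_1\subset\Sigma$, such that for $i=0,1$ we have $\vartheta=i$ on $E_i$, and $\nu_\Sigma-2\nu_{E_i}$ has total variation at most $5\eta$.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the set of $w\in\Sigma$ for which $|P_\tau(w,\cdot)|_2^2$ and $|P_\tau(\cdot,w)|_2^2$ are at most $B/\eta$. By (b), $|\Sigma\setminus\Sigma'|\leq2\eta$. Tile $\Sigma$ by cubes $c$ of side $1/D$. The density of $\nu_{c\cap\Sigma'}$ has $L^2$ norm at most $|c|B/\eta$. Hence, for independent random signs,
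\[ \E\,\Big|\sum_c\pm\,\nu_{c\cap\Sigma'}\Big|_2^2\leq D^{-2m}B^2\eta^{-2}\leq\eta^2 . \]
So we can fix the signs in such a way that $\sum_c\pm\nu_c$ has total variation at most $3\eta$.

Let $E_0$ be the union of the open cubes with a minus sign. Let $E_1$ be the set of points in the cubes with a plus sign which are at distance more than $D^{-2}$ from the boundary of their cube. The part of these cubes left out of $E_1$ has measure at most $4m/D\leq\eta$, which gives the bound $5\eta$. For $\vartheta$ we take a sum of bump functions, one in each cube with a plus sign.
\end{proof}

Let $\Gamma$ be the time-one map, on $\cW\times\cR$, of the Hamiltonian
\[ \Theta(w,v)=\frac{\mu}{2\pi}\,\vartheta(w)\cos2\pi\varphi,\qquad |\Theta|_{C^{2n}}\lesssim1/D. \]
It is the identity outside $\Sigma\times\cR$, and $\Gamma(w,v)=(w,\kappa^iv)$ for $w\in E_i$. It leaves $\varphi$ unchanged. For fixed $v$, it acts on $w$ as a measure-preserving bijection which moves points by less than $\rho/T$. The \emph{coupled chain} is
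\[ z_{t+1}=F_*(z_t)+(\zeta_t,0),\qquad F_*=(F_V\times A)\circ\Gamma . \]
It preserves the measure of $\cW\times\cR$, and we take it stationary unless a starting point is specified. For a function $g$ on $\cW\times\cR$ we put $\cF(g)=\E|g(z_1)-g(z_0)|$.

\paraga The next proposition says that an almost invariant function cannot be correlated with the action $J$. Lemma~\ref{sample} will show that such a function is invariant under $\kappa$ up to an error of order $\eta$. This is not sufficient, since $\kappa$ has to be iterated $M\gg1/\eta$ times. We will get rid of the error by a second use of property (b).

\begin{proposition}\label{transport}
For every measurable $g:\cW\times\cR\to[-1,1]$,
\[ \Big|\int g\,\chi\Big|\lesssim K^{-\delta}+M\eta^{-2}\cF(g). \]
\end{proposition}

\begin{proof}
We have $g=-1+\int_{-1}^1\mathbf 1_{g>\gamma}\,d\gamma$, $\cF(g)=\int_{-1}^1\cF(\mathbf 1_{g>\gamma})\,d\gamma$ and $\int\chi=0$. So we may assume that $g$ takes only the values $0$ and $1$. Write $\cF=\cF(g)$. The probability that $g$ changes along $t$ given consecutive steps of the coupled chain is at most $t\cF$. In this proof, $w_t$ always denotes the pump chain.

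\medskip

{\it First step.} For $v,v'\in\cR$ and $E\subset\Sigma$, define
\begin{align*}
e(v)&=\Pb\big(w_0\in\Sigma,\ g(w_{-\tau},A^{-\tau}v)\neq g(w_0,v)\big),\\
d_E(v,v')&=\Pb\big(w_0\in E,\ g(w_{-\tau},A^{-\tau}v)\neq g(w_\tau,A^\tau v')\big).
\end{align*}
Compare successively the values of $g$ at
\[ (w_0,v),\quad (w_{-\tau},A^{-\tau}v),\quad (w_\tau,A^\tau\kappa v),\quad (w_{-\tau},A^{-\tau}\kappa v),\quad (w_0,\kappa v). \]
Together with Lemma~\ref{sample}, this gives
\begin{align}
\int_\Sigma|g(w,v)-g(w,\kappa v)|\,dw
&\leq e(v)+d_\Sigma(v,\kappa v)+d_\Sigma(\kappa v,\kappa v)+e(\kappa v)\nonumber\\
&\leq10\eta+\Delta(v),\label{rough}
\end{align}
where
\[ \Delta(v)=e(v)+e(\kappa v)+2d_{E_1}(v,\kappa v)+2d_{E_0}(\kappa v,\kappa v). \]

Suppose that $w_0\in\Sigma$ and that the pump chain has no other visit to $\Sigma$ in $[-\tau,\tau]$. The coupled chain through $(w_0,v)$, with the same noises, is then $(w_t,A^tv)$ for $-\tau\leq t\leq0$. If moreover $w_0\in E_i$, it is $(w_t,A^t\kappa^iv)$ for $1\leq t\leq\tau$. By (c) and~(\ref{once}), it follows that $\int\Delta(v)\,dv\leq10\tau\cF$ up to a negligible term.

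\medskip

{\it Second step.} Call $w\in\cG$ \emph{regular} if $|P_\tau(w,\cdot)|_2^2\leq KB$ and if, with probability at least $1/2$, the pump chain starting at $w$ first visits $\Sigma$ at a time in $[\tau,T]$. By (b) and (d), the set $\cW_{\rm reg}$ of regular points has a complement of measure $\lesssim K^{-\delta}$. For regular $w$, let $t=t(w)$ be the smallest time in $[\tau,T]$ at which the first visit occurs with probability at least $1/(2T)$. Put $g_w(v)=g(w,A^{-t}v)$.

Let $w$ be regular and let $\Delta(v)\leq\eta$. By~(\ref{rough}) and the Cauchy--Schwarz inequality, the pump chain starting at $w$ satisfies
\[ \Pb\big(w_t\in\Sigma,\ g(w_t,v)\neq g(w_t,\kappa v)\big)\leq\sqrt{11\eta KB}\leq\frac1{4T}. \]
So, with probability at least $1/(4T)$, the first visit occurs at the time $t$ and $g(w_t,v)=g(w_t,\kappa v)$. On this event, the coupled chains starting at $(w,A^{-t}v)$ and at $(w,A^{-t}\kappa v)$ arrive at $(w_t,v)$ and at $(w_t,\kappa v)$. If $g_w(v)\neq g_w(\kappa v)$, then $g$ must change along one of them.

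Let $\pi(z)$ be the probability that $g$ changes during the first $T$ steps of the coupled chain starting at $z$, so that $\int\pi\leq T\cF$. We have proved that for all regular $w$ and all $v$,
\[ |g_w(v)-g_w(\kappa v)|\leq4T\big(\pi(w,A^{-t}v)+\pi(w,A^{-t}\kappa v)\big)+\Delta(v)/\eta . \]
Integrating, we get, up to a negligible term,
\begin{equation}\label{fine}
\int_{\cW_{\rm reg}}\int_\cR|g_w-g_w\circ\kappa|\,dv\,dw\leq(8T^2+10\tau/\eta)\cF\leq\eta^{-2}\cF .
\end{equation}

\medskip

{\it Third step.} Since $\chi\circ A=\chi$, and since $A$ and $\kappa$ preserve the measure,
\[ \Big|\int_\cR g(w,v)\chi(v)\,dv\Big|=\Big|\int_\cR g_w\chi\Big|
\leq\int_\cR\Big|\frac1M\sum_{0\leq i<M}\chi\circ\kappa^i\Big|+M\int_\cR|g_w-g_w\circ\kappa| . \]
The geometric sum is $\lesssim\min\big(1,(M\mu|\sin2\pi\varphi|)^{-1}\big)$ after division by $M$. As $M\mu=K^2$, the first term on the right is $\lesssim1/K$. It remains to integrate over $\cW_{\rm reg}$, to use~(\ref{fine}), and to add the measure of $\cW\setminus\cW_{\rm reg}$.
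\end{proof}

\paraga To remove the noise, we need to know that the coupled chain does not come back very close to a previous position. We know nothing about the pump outside $\cG$, where it may have almost periodic islands. But there the rotor turns freely, and this prevents a return.

\begin{proposition}\label{noreturn}
Write $z_t=(w_t,\varphi_t,J_t)$ for the coupled chain. For $1\leq q\leq N$,
\[ \Pb\big(\|w_q-w_0\|\leq3r,\ \|\varphi_q-\varphi_0\|\leq3r\big)\lesssim N\sqrt B\,r . \]
\end{proposition}

\begin{proof}
Call $s$ a \emph{visit} if $w_s\in\Sigma$, and then let $w'_s\in\Sigma$ be the first component of $\Gamma(z_s)$. Until the neighbouring visits, the sequence $w_t$ is a pump chain through $w_s$ before the time $s$, and a pump chain through $w'_s$ after it. The map $\Gamma$ preserves both $\Sigma\times\cR$ and the measure, so (c) applies to each of these two pieces. Discarding an event of negligible probability, we may assume that for every visit $s\in[0,q)$ both are straight for $\tau$ steps. In particular there is no other visit within $\tau$ steps of $s$.

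If there is no visit in $[0,q)$, then $\varphi_q-\varphi_0=qJ_0$. This variable is uniform in $\T$, so this case has probability at most $6r$. Otherwise let $s$ be the last visit in $[0,q)$. It suffices to bound the contribution of each $s$ by $6\sqrt B\,r$. We use the fact that a measure on $\cW$ with density $\phi$ gives mass at most $6r|\phi|_2$ to a cube of radius $3r$.

Suppose $q-s\geq\tau$, and condition on $z_0,\dots,z_s$. On the event considered, the law of $w_q$ is dominated by $P_{q-s}(w'_s,\cdot)$. By (b), the contribution is at most
\[ 6r\int_\Sigma|P_\tau(w,\cdot)|_2\,dw\leq6\sqrt B\,r. \]

Suppose $s\geq\tau$, and condition on $z_0,\dots,z_{s-\tau}$. There is no visit in $[s-\tau,s)$, so the position of the rotor at the time $s$ is determined, and the law of $w_s$ is dominated by $\mathbf 1_\Sigma P_\tau(w_{s-\tau},\cdot)$. To get $w_q$, one applies a fixed measure-preserving bijection and then $q-s$ steps of the pump chain. Neither operation increases the $L^2$ norm. By the second part of (b), the contribution is at most
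\[ 6r\int_\cW|\mathbf 1_\Sigma P_\tau(w,\cdot)|_2\,dw\leq6\sqrt B\,r. \]

Finally, suppose $s<\tau$ and $q-s<\tau$. By straightness, $\|x_q-x_0-qy_s\|\leq4\rho$. But $\|qy_s\|\geq3\lambda$, because $w_s\in\Sigma$ and $q\leq2\tau$. So $\|x_q-x_0\|>3r$, and this case does not contribute.
\end{proof}

\paraga We can now put the pieces together. We first prove the drift for the coupled chain, then for a symplectic map, and finally for a flow. We denote by $\Phi^G_t$ the flow of a Hamiltonian $G$, and we put $\Phi^G=\Phi^G_1$.

\begin{proof}[Proof of Theorem~\ref{main}]
{\it First step.} Let $\mathcal P$ be the Markov operator of the coupled chain. For $\ell\geq1$, let $g$ be the real or the imaginary part of $\ell^{-1}\sum_{0\leq t<\ell}\mathcal P^t\bar\chi$. Then $|g|\leq1$ and $|g-\mathcal Pg|\leq2/\ell$, so
\[ \cF(g)^2\leq\E|g(z_1)-g(z_0)|^2=2\int g\,(g-\mathcal Pg)\leq4/\ell . \]
By Proposition~\ref{transport}, the correlations $c_t=\E\,\chi(z_0)\bar\chi(z_t)$ satisfy
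\[ \Big|\sum_{0\leq t<\ell}c_t\Big|\lesssim\ell K^{-\delta}+M\eta^{-2}\sqrt\ell . \]
By stationarity and the definition of $N$,
\begin{equation}\label{birk}
\E\,\Big|\frac1N\sum_{0\leq t<N}\chi(z_t)\Big|^2\leq\frac2{N^2}\sum_{\ell=1}^N\Big|\sum_{0\leq t<\ell}c_t\Big|\lesssim K^{-\delta}.
\end{equation}

\bigskip

{\it Second step.} Tile the torus of the variables $(w,\varphi)$ by cubes $c$ of side $r$. The \emph{core} of $c$ is the set of its points at distance at least $2r^2$ from its boundary. Let $\vartheta_c$ be a bump function supported in the interior of $c$, equal to $1$ at distance at least $r^2$ from the boundary, with $|\vartheta_c|_{C^{2n}}\lesssim r^{-4n}$. Let the $\xi_c$ be independent and uniform in $[-\sigma,\sigma]^{2m}$. Let $l_c(w)$ be the affine function on $c$, vanishing at its center, whose Hamiltonian vector field is $\xi_c$. We put
\[ U=\sum_c\vartheta_c\,l_c,\qquad F=\Phi^U\circ F_* . \]
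Then $|U|_{C^{2n}}\lesssim\sigma r^{-4n}=r$, and above the core of $c$ the map $\Phi^U$ is the translation $(w,v)\mapsto(w+\xi_c,v)$.

Take $z_0$ uniform and independent of the $\xi_c$. Consider the event that $F_*(z_0),\dots,F_*(z_{N-1})$ lie above the cores of $N$ distinct cubes. It makes sense both for the coupled chain and for the orbit $z_t=F^t(z_0)$. Restricted to this event, the two processes have the same law, since at each step the orbit uses a variable $\xi_c$ which it has not used before.

For the coupled chain, each $F_*(z_t)$ is uniform, and it misses the cores with probability $\lesssim r$. If $F_*(z_t)$ and $F_*(z_{t'})$ lie above the same cube, then the $(w,\varphi)$ components of $z_{t+1}$ and $z_{t'+1}$ are within $3r$ of each other. By Proposition~\ref{noreturn}, our event fails with probability $\lesssim Nr+N^3\sqrt B\,r\lesssim1/K$.

Hence~(\ref{birk}) also holds for the orbit, on average over the $\xi_c$. We fix these variables so that
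\[ \int_{\cW\times\cR}\Big|\frac1N\sum_{0\leq t<N}\chi\circ F^t\Big|^2\lesssim K^{-\delta}. \]
The set $Z$ where the average of $\chi\circ F^t$ has modulus at least $1/2$ then has measure $\lesssim K^{-\delta}$.

\bigskip

{\it Third step.} Write $\theta=(\varphi,x,\theta_n)$ and $I=(J,y,I_n)$, so that $h=h_0+I_n$ with $h_0=\frac12(J^2+|y|^2)$. We regard $\Theta$, $V$ and $U$ as functions on $\T^{n-1}\times\R^{n-1}$. The map $F$ lifts to
\[ \tilde F=\Phi^U\circ\Phi^V\circ\Phi^{h_0}\circ\Phi^\Theta . \]
For $i=1,2,3$, choose a smooth function $b_i$ with integral $1$ and compact support in $(\frac{i-1}3,\frac i3)$. For $\theta_n\in[0,1]$, set
\[ f=b_1(\theta_n)\,\Theta\circ\Phi^{h_0}_{-\theta_n}+b_2(\theta_n)\,V\circ\Phi^{h_0}_{1-\theta_n}+b_3(\theta_n)\,U\circ\Phi^{h_0}_{1-\theta_n}. \]
This defines a smooth function on $\T^n\times\R^n$, independent of $I_n$, and
\[ |f|_{C^k(\cD_R)}\lesssim|\Theta|_{C^k}+|V|_{C^k}+|U|_{C^k}\lesssim K^{-\delta}. \]
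For $H=h+f$ we have $\dot\theta_n=1$. In the coordinates moving with the flow of $h_0$, the motion from $\theta_n=0$ to $\theta_n=1$ consists of the time-one maps of $\Theta$, $V\circ\Phi^{h_0}$ and $U\circ\Phi^{h_0}$, in this order. So the return map to $\{\theta_n=0\}$, in the variables $(\varphi,x,J,y)$, is $\tilde F$.

Consider a solution which stays in $\cD_R$ for $0\leq t\leq N$. It crosses $\{\theta_n=0\}$ at $N$ consecutive points of an orbit of $\tilde F$. The corresponding values of $J$ differ from the first one by less than $2R\leq\Lambda/6$, so the average of $\chi$ over these points has modulus at least $\cos(\pi/3)=1/2$. The first crossing therefore lies in the part of $\T^{n-1}\times(-R,R)^{n-1}$ which projects to $Z$, a set of Lebesgue measure $\lesssim K^{-\delta}$. The flow between two values of $\theta_n$ preserves the volume in $(\varphi,x,J,y)$. By Fubini's theorem, the initial conditions of such solutions fill a set of measure $\lesssim K^{-\delta}$.

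To conclude, take $K=\lceil\eps^{-2/\delta}\rceil$. For $\eps$ small enough, both this measure and $|f|_{C^k(\cD_R)}$ are less than $\eps$. As $N$ is a power of $K$ whose exponent depends only on $n$, we have $N\leq\eps^{-a}$ for some $a=a(n,k)$.
\end{proof}

\end{document}
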